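\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\E}{{\sf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The probability of a factor in a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a fixed graph without isolated vertices, let $d^*(H)$ be the largest value of $e(H')/(v(H')-1)$ over its subgraphs, and let $\lambda$ be the expected number of vertices of $G(n,p)$ that lie in no copy of $H$. We show that if $v(H)$ divides $n$ and $p=\omega(n^{-1/d^*(H)})$, then $G(n,p)$ has an $H$-factor with probability $e^{-(1+o(1))\lambda}$.

The formula holds far below the threshold, as well as at and above it. Below the threshold we also show that a largest $H$-packing typically misses $(1+o(1))\lambda$ vertices, and we find the lower tail of this number. The results include perfect matchings in random hypergraphs.
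\end{abstract}
\maketitle

\section{Introduction}

Fix a graph $H$ with $v$ vertices, none isolated, and $m$ edges. An $H$-\emph{packing} in a graph is a set of vertex-disjoint copies of $H$, and an $H$-\emph{factor} is a packing that uses every vertex. We study the probability that the random graph $G(n,p)$ has an $H$-factor. \emph{In the statements of our results $n$ is always a multiple of $v$, and $p<1$.}

There are two obvious reasons why a factor might not exist. To describe the first, put
$$d(H)=\frac{e(H)}{v(H)-1},\qquad d^*(H)=\max_{H'\sub H}d(H'),\qquad p_0=n^{-1/d^*(H)},$$
where $H'$ has at least two vertices. One calls $H$ \emph{balanced} if it attains the maximum, and \emph{strictly balanced} if no other $H'$ does. When $p=o(p_0)$, a densest subgraph of $H$ typically has only $o(n)$ copies, which is too few for a factor.

The second reason is local. Call a vertex \emph{uncovered} if it lies in no copy of $H$. Let $q$ be the probability that a given vertex of $G(n,p)$ is uncovered, let $X$ be the number of uncovered vertices, and put
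$$\lambda=\E X=nq.$$
If vertices were covered independently and nothing else mattered, then for $p=\omega(p_0)$ the probability of a factor would be $(1-q)^n=e^{-(1+o(1))\lambda}$.

Most earlier work locates the point at which this probability passes from near $0$ to near $1$. For perfect matchings this was done by Erd\H os and R\'enyi \cite{ER}. Johansson, Kahn and Vu \cite{JKV} proved that for strictly balanced $H$ the threshold is $p_0(\log n)^{1/m}$. They showed moreover that, given $C$, at a large enough multiple of the threshold the number of factors is within $e^{O(n)}$ of its mean with probability at least $1-n^{-C}$. For general $H$ they obtained the upper bound $p_0n^{o(1)}$ and conjectured the correct order. The bound $O(p_0\log n)$ follows from the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}. Extending \cite{AY,Ruc}, Gerke and McDowell \cite{GM} proved the conjecture when some vertex of $H$ lies in no subgraph of density $d^*(H)$.

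Kahn \cite{Kahn1,Kahn2} found the sharp threshold and the hitting time for perfect matchings in random hypergraphs. Couplings due to Riordan \cite{Rio} and Heckel \cite{Hec} carry such results over to graphs. They have led to the sharp threshold for every strictly balanced $H$, proved by Burghart, Heckel, Kaufmann, M\"uller and Pasch \cite{BHKMP}, and to hitting times for cliques and certain other graphs \cite{HKMP,BKMP}.

Less is known away from the threshold. Above it, Alon and Krivelevich \cite{AK} showed that the probability of having no perfect matching is asymptotic to that of having an isolated vertex, and Yan \cite{Yan} recently gave exponential estimates for the probability of having no clique factor or near-factor. Below it, the size of a largest matching in $G(n,p)$ is well understood (see e.g.\ \cite{BT,Fri}). For triangles, however, we know of no earlier determination of the logarithm of the probability of a factor in this range.

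\section{New results}

Our main result is that the naive guess is right for every $H$, on both sides of the threshold.

\begin{theorem}\label{main}
If $p=\omega(p_0)$, then
$$\Pr(\text{$G(n,p)$ has an $H$-factor})=e^{-(1+o(1))\lambda}.$$
\end{theorem}

For example, let $H$ be strictly balanced and let $D(p)=\Theta(n^{v-1}p^m)$ be the expected number of copies of $H$ at a vertex. If $D(p)\to\infty$ and $D(p)=n^{o(1)}$, then the inequalities of Harris and Janson give $q\sim e^{-D(p)}$. So the probability of a factor is
$$\exp\big[-(1+o(1))\,ne^{-D(p)}\big].$$
The threshold is at $D(p)\sim\log n$, but the formula holds however slowly $D(p)$ grows.

Below the threshold, even the upper bound in Theorem \ref{main} cannot be obtained by estimating $\Pr(X=0)$. Take $H=K_5$ and $\lambda=n^{9/10}$. With probability $\exp[-n^{4/5+o(1)}]$, a given set of $10p^{-1}\log n$ vertices is a clique in which every vertex of the graph has at least four neighbors. Thus $\Pr(X=0)=e^{-o(\lambda)}$.

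Some lower bound on $p$ is needed. For a set $E$ of edges, let $\rk E$ be the number of vertices it touches minus the number of components it forms. A routine moment calculation (Section \ref{Tools}) gives, for all $p$,
\begin{equation}\label{small}
\Pr(\text{$G(n,p)$ has an $H$-factor})=e^{O(n)}\min_{E\sub E(H)}\big(n^{\rk E}p^{|E|}\big)^{n/v}.
\end{equation}
For $p=o(p_0)$ this is $e^{-\omega(n)}$, while $\lambda\le n$. Together, (\ref{small}) and Theorem \ref{main} determine the logarithm of the probability asymptotically except when $p=\Theta(p_0)$.

Theorem \ref{main} is the extreme case of a statement about packings. Let $\df(G)=\df_H(G)$ be the number of vertices missed by a largest $H$-packing of $G$, and write $\df$ for $\df(G(n,p))$. Clearly $\df\ge X$.

\begin{theorem}\label{pack}
Suppose $p=\omega(p_0)$ and $\lambda\to\infty$.

{\rm (a)} With high probability $\df=(1+o(1))\lambda$.

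{\rm (b)} If $j=j(n)$ is a multiple of $v$ with $0\le j\le\lambda$, then
$$\Pr(\df\le j)=e^{-\lambda+o(\lambda)}\lambda^j/j!.$$

{\rm (c)} If $H$ is balanced and $\lambda\le n^{1/2-\eps}$ for a fixed $\eps>0$, then with high probability there is an $H$-packing with $\lfloor (n-X)/v\rfloor$ members.
\end{theorem}

The exponent $1/2$ in (c) is best possible already for $H=K_2$, because of pairs of leaves with a common neighbor.

At and above the threshold we get the following.

\begin{corollary}\label{cor}
If $p=\omega(p_0)$, then $\Pr(\df>0)\sim\Pr(X>0)$.
\end{corollary}

In particular, the threshold for an $H$-factor is the larger of $p_0$ and the threshold for covering all vertices, as predicted by Conjecture 1.1 of \cite{JKV}. The counting theorem of \cite{JKV} also holds for every $H$, with the best possible probability. Let $\Phi$ be the number of $H$-factors in $G(n,p)$.

\begin{theorem}\label{count}
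If $p=\omega(p_0)$, then $\Pr(\Phi> e^{-(2m+5)n}\,\E\Phi)=e^{-(1+o(1))\lambda}$.
\end{theorem}

Finally, all our definitions make sense for $k$-uniform hypergraphs.

\begin{theorem}\label{hyper}
Theorems \ref{main} and \ref{pack} hold for a $k$-uniform $H$ without isolated vertices, provided $\log(1/q)=o\big(np_0^{-1}\log\frac1{1-p}\big)$. In particular, if $pn^{k-1}\to\infty$, then the binomial random $k$-uniform hypergraph has a perfect matching with probability
$$\exp\Big[-(1+o(1))\,n(1-p)^{\binom{n-1}{k-1}}\Big].$$
\end{theorem}

\noindent{\bf Notation and conventions.}
We write $V=[n]$ and $d=d^*(H)$. For $F\sub V(H)$, $e(F)$ is the number of edges inside $F$, so $e(F)\le d(|F|-1)$ for nonempty $F$. Asymptotic statements refer to an arbitrary sequence of pairs $(n,p)$ with $n\to\infty$, and $n$ is assumed large. Logarithms are natural.

We put $p=1-e^{-t}$ and call $t$ the \emph{time} of $G(n,p)$. The union of independent random graphs of times $s$ and $s'$ then has time $s+s'$. We write $q=q(n,t)$ and
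$$\Lambda=\Lambda(n,t)=\log(1/q),\qquad \kappa=t/p_0 .$$
Except in (\ref{small}) we assume $p=\omega(p_0)$, so $\kappa\to\infty$. Since an isolated vertex is uncovered, $\Lambda\le tn$, and hence
\begin{equation}\label{localglobal}
\Lambda=o(\kappa n).
\end{equation}
We will see in Lemma \ref{g} that $\Lambda=\Omega(\kappa)$, so $q\to0$.

\section{Outline}\label{Outline}

Here we deduce Theorems \ref{main} and \ref{pack} and Corollary \ref{cor} from lemmas to be proved later. The main idea is that a small fraction of the edges is enough to deal with everything except local obstructions.

Given a graph $\Gamma$, call two vertex sets \emph{separated} if they are disjoint and no edge of $\Gamma$ joins them.

\begin{definition}
A graph $W$ on $V$ is a \emph{$(\Delta,\beta)$-absorber} if there are a set $B\sub V$ with $|B|\le\beta n/\Delta$, and a graph $\Gamma$ on $V$ with all degrees less than $\Delta$ and no edge meeting $B$, such that
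$$\df(W-(B\cup D))<v$$
whenever $D$ is a union of at most $|B|$ pairwise separated sets of size at most $v$.
\end{definition}

So to find a factor in a graph containing $W$, it is enough to cover $B$ by pairwise separated copies of $H$.

\begin{theorem}\label{absorb}
For every $\beta>0$ there is a $\Delta$ such that a random graph on $V$ of time $s=\omega(p_0)$ is a $(\Delta,\beta)$-absorber with probability $1-e^{-\Omega(ns/p_0)}$.
\end{theorem}

We take $s$ to be a small constant times $t$. By (\ref{localglobal}), the error probability is then smaller than any fixed power of $q$.

Passing to a subsequence, we may assume that $\lambda$ has a limit in $[0,\infty]$, and that we are in either the \emph{dense range} $\Lambda=\omega(\log n)$ or the \emph{sparse range} $\Lambda=O(\log n)$. In the dense range $\lambda\to0$, and Theorem \ref{main} and Corollary \ref{cor} follow from the next lemma.

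\begin{lemma}\label{dense}
In the dense range, $\Pr(X>0)=\lambda-o(q)$ and $\Pr(X=0,\ \df>0)=o(q)$.
\end{lemma}

\emph{For the rest of this section we are in the sparse range.}

\begin{lemma}\label{moments}
For each fixed $b$, $\E[X(X-1)\cdots(X-b+1)]\sim\lambda^b$.
\end{lemma}

It follows that $\Pr(X>0)\sim1-e^{-\lambda}$. (Use Bonferroni's inequality, the method of moments or Chebyshev's inequality, according as the limit of $\lambda$ is zero, finite and positive, or infinite.) So Theorem \ref{main} implies Corollary \ref{cor}. Also, if $\lambda\to\infty$ then $X\sim\lambda$ with high probability.

Call $H$ \emph{split} if each of its components $A$ has $d(A)=d$. Balanced graphs are split.

\begin{lemma}\label{reduce}
There are a split spanning subgraph $H_0$ of $H$, with no isolated vertices and $d^*(H_0)=d$, and a time $t'\in[t/2,t]$, with the following properties.

{\rm (a)} The values of $q$ for $H_0$ at times $t$ and $t'$ are both asymptotic to its value for $H$ at time $t$.

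{\rm (b)} If $G$ is a graph on $V$ with $\df_{H_0}(G)\le n/2$, and $G'$ is random of time $t-t'$, then $\df_H(G\cup G')\le\df_{H_0}(G)$ with probability $1-n^{-\omega(1)}$.
\end{lemma}

We always have $\df_H\ge\df_{H_0}$, and in the sparse range $n^{-\omega(1)}=o(\lambda)$. So Theorem \ref{main} and parts (a), (b) of Theorem \ref{pack} for $H$ follow from the same statements for $H_0$ at times $t$ and $t'$. We may therefore assume that $H$ is split.

\begin{lemma}\label{excess}
If $H$ is split, then $\E\max\{\df-X-v+1,0\}=O(nq^{2-\eps})$ for each fixed $\eps>0$.
\end{lemma}

By Markov's inequality this gives parts (a) and (c) of Theorem \ref{pack}. Since $\df$ is a multiple of $v$, it also gives $\Pr(X=0,\ \df>0)=o(\lambda)$, and hence Theorem \ref{main} when $\lambda$ is bounded. Two more lemmas handle the remaining case.

\begin{lemma}\label{lower}
If $H$ is split and $\lambda\to\infty$, then $\Pr(\df=0)\ge e^{-(1+o(1))\lambda}$.
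\end{lemma}

\begin{lemma}\label{add}
Suppose $H$ is split, $\lambda\to\infty$ and $0\le u,j\le\lambda$. Let $G^+=G(n+u,p)$ and let $U$ be a fixed set of $u$ of its vertices. Then
$$\Pr\big(\text{all vertices of $U$ are uncovered in $G^+$}\ \big|\ \df(G^+-U)\le j\big)\ge q^ue^{-o(\lambda)}.$$
\end{lemma}

Let $\mathcal E_U$ be the intersection of the two events in Lemma \ref{add}. If some $\mathcal E_U$ holds, then $G^+$ has at most $u+j$ uncovered vertices. So at most $\binom{u+j}{u}$ of these events hold at once, and
$$\binom{u+j}{u}\ \ge\ \binom{n+u}{u}q^ue^{-o(\lambda)}\Pr(\df\le j).$$
With $u=\lfloor\lambda\rfloor-j$ this yields
$$\Pr(\df\le j)\le\frac{(u+j)!}{j!\,\lambda^u}\,e^{o(\lambda)}=\frac{\lambda^j}{j!}\,e^{-\lambda+o(\lambda)}.$$

For the reverse inequality, apply Lemmas \ref{lower} and \ref{add} with $(n-j,j,0)$ in place of $(n,u,j)$. Here $q(n-j,t)\sim q$, by Lemma \ref{cont} below with $\delta=q$. The events $\mathcal E_U$ are now disjoint and each implies $\df=j$, so
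$$\Pr(\df= j)\ge\binom njq^je^{-\lambda-o(\lambda)}=\frac{\lambda^j}{j!}\,e^{-\lambda-o(\lambda)}.$$
This proves Theorem \ref{pack}(b), and the case $j=0$ completes Theorem \ref{main}.\qed

\medskip
Section \ref{Tools} collects standard tools. Theorem \ref{absorb} is proved in Sections \ref{Flex} and \ref{Abs}, Lemma \ref{dense} in Section \ref{Unc}, and Lemmas \ref{moments} and \ref{reduce} in Section \ref{Blocks}. Sections \ref{PE} and \ref{PL} contain the proofs of the last three lemmas. Hypergraphs are treated in Section \ref{Ext}, and Theorem \ref{count} in the appendix.

\section{Tools}\label{Tools}

We freely use Harris' inequality, the bounded differences inequality and Chernoff's bounds (see \cite{JLR}). We apply the last also to sums of indicators whose conditional probabilities given the past are bounded above or below. Applying bounded differences to the Hamming distance from an event gives the following.

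\begin{lemma}\label{hamming}
In a product of at most $n$ finite probability spaces, any two events of probability at least $e^{-K}$ contain points that differ in at most $\sqrt{2nK}$ coordinates.
\end{lemma}

Janson's inequality \cite[Theorem 2.14]{JLR} concerns the number $Z$ of members of a family of edge sets that are present in a random graph. It says that
$$\Pr(Z\le(1-\eps)\E Z)\le\exp[-\eps^2(\E Z)^2/(2\bar\Delta)]\qquad(0<\eps\le1),$$
where $\bar\Delta$ is the expected number of ordered pairs of present members, possibly equal, that share an edge. For an edge probability $\pi$ and $\emptyset\ne A\subsetneq V(H)$, put
$$\Psi(\pi)=\min_{e(F)>0}n^{|F|}\pi^{e(F)},\qquad \mu_A(\pi)=\min_{F\supset A,\ e(F)>e(A)}n^{|F|-|A|}\pi^{e(F)-e(A)} .$$
If $\pi\ge p_0$, then
\begin{equation}\label{psi}
\Psi(\pi)\ge n\pi/p_0\qquad\text{and}\qquad\mu_{\{a\}}(\pi)\ge\pi/p_0\quad(a\in V(H)).
\end{equation}
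When $Z$ counts labeled copies of $H$ in $G(n,\pi)$, we have $(\E Z)^2/\bar\Delta=\Omega(\Psi(\pi))$.

\begin{lemma}\label{janson}
Let $\psi_1,\dots,\psi_b$ be injections of $A$ with disjoint images, and let $S$ be a set of between $n/3$ and $n$ further vertices. Let all pairs be edges independently with probability $\pi$. Say $\psi_i$ \emph{extends} if it can be continued into $S$ to an injection of $V(H)$ taking each edge not inside $A$ to an edge. Then the probability that no $\psi_i$ extends is at most $\exp[-\Omega(\min\{b\mu_A(\pi),\Psi(\pi)\})]$.
\end{lemma}

\begin{proof}
Let $Z$ count extensions, so $\E Z=\Theta(bn^{v-|A|}\pi^{m-e(A)})$. Classify a pair of extensions by the set $F\sub V(H)$ that the first maps into the image of the second. Two extensions of the same $\psi_i$ share at most $e(F)-e(A)$ required edges, and such pairs contribute $O(1/(b\mu_A))$ to $\bar\Delta/(\E Z)^2$. For other pairs $F\cap A=\emptyset$ and at most $e(F)$ edges are shared; these contribute $O(1/\Psi)$.
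\end{proof}

Next is the planting trick of Achlioptas and Coja-Oghlan \cite{AC}. Let $\phi(G)$ count the $H$-factors of a binomial random graph $G$, or the perfect matchings of a binomial random hypergraph, and let $M$ be a fixed factor or perfect matching on the same vertices. Then
\begin{equation}\label{bias}
\Pr(\phi(G\cup M)=i)=i\Pr(\phi(G)=i)/\E\phi(G).
\end{equation}
Indeed, this is double counting if $M$ is uniformly random, and by symmetry the left side does not depend on $M$. In particular
\begin{equation}\label{plant}
\Pr\big(\phi(G\cup M)\le y\,\E\phi(G)\big)\le y.
\end{equation}

Haxell's theorem \cite{Hax1,Hax2} concerns a graph with vertex classes $V_1,\dots,V_b$ in which no independent set meets every class. It gives a nonempty $I\sub[b]$ and a set of at most $2(|I|-1)$ vertices containing a neighbor of each vertex of $\bigcup_{i\in I}V_i$. Making two sets adjacent when they are not separated, we obtain the following.

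\begin{lemma}\label{haxell}
Let $\Gamma$ have all degrees less than $\Delta$, and let $\mathcal P_1,\dots,\mathcal P_b$ be families of vertex sets of size at most $v$. Suppose that for every nonempty $I\sub[b]$ and every set $T$ of at most $2v\Delta|I|$ vertices, some member of $\bigcup_{i\in I}\mathcal P_i$ misses $T$. Then one can choose pairwise separated sets, one from each $\mathcal P_i$.
\end{lemma}

A random set $M$ is \emph{$\sigma$-spread} if $\Pr(E\sub M)\le\sigma^{|E|}$ for all $E$. We use the following theorem once.

\begin{theorem}[\cite{FKNP}]\label{fknp}
There is a constant $K$ such that, for large $\ell$, if $M$ is a $\sigma$-spread subset of a finite set and $|M|\le\ell$, then a binomial random subset of density $K\sigma\log\ell$ contains a possible value of $M$ with probability at least $1/2$.
\end{theorem}

\begin{lemma}\label{spread}
Let $J$ be a fixed loopless multigraph with at least one edge. Take a class of $N$ nodes for each vertex of $J$, and number each class by an independent uniform bijection with $[N]$. Let $M$ be the edge set of the $N$ copies of $J$ formed by equally numbered nodes. Then $\Pr(E\sub M)\le(e^2/N)^{\rk E}$ for all $E$, and $M$ is $(e^2/N)^{1/d^*(J)}$-spread.
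\end{lemma}

\begin{proof}
Suppose $E$ touches $j$ nodes and forms $c\le j/2$ components. There are at most $N^c$ ways to give each component a number, and each occurs with probability at most $(e/N)^j$. Since $j\le2(j-c)$, the first claim follows. For the second, note that $|E|\le d^*(J)\rk E$ whenever $E\sub M$ is possible.
\end{proof}

Take $J=H$ and $N=u/v$, and let $M,M'$ be independent. By the second moment method, $G(u,p)$ has an $H$-factor with probability at least $1/\E p^{-|M\cap M'|}$. Bounding $p^{-|M\cap M'|}$ by $\sum_{E\sub M\cap M'}p^{-|E|}$ gives
\begin{equation}\label{second}
\Pr(\df(G(u,p))=0)\ge\Big[\sum_{E\sub E(H)}p^{-|E|}(e^2v/u)^{\rk E}\Big]^{-u/v}.
\end{equation}
With $u=n$ this is the lower bound in (\ref{small}). The upper bound is Markov's inequality, since $K_n$ has at most $n!/((n/v)!)^{v-\rk E}$ subgraphs isomorphic to $n/v$ disjoint copies of $(V(H),E)$.

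\section{Flexibility}\label{Flex}

We first build the absorber in a random $v$-uniform hypergraph with a linear number of edges. Let $e_1,e_2,\dots$ be independent uniform $v$-subsets of $V$. A set is \emph{matchable} in a hypergraph if it is a disjoint union of edges.

\begin{lemma}\label{flex}
Let $0<\eta<1$ and let $K$ be a sufficiently large constant. With probability $1-e^{-\Omega(n)}$, the hypergraph with edges $e_1,\dots,e_{Kn}$ has these properties:

{\rm (a)} every set of at least $\eta n$ vertices contains an edge;

{\rm (b)} for every matchable $S$, the set $S\sm Z$ is matchable for all but at most $\eta n^v$ of the $v$-subsets $Z$ of $S$.
\end{lemma}

The first step of the proof is close to the proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

\begin{proof}
Part (a) fails with probability at most $2^n(1-\eta^v/2)^{Kn}$. In the proof of (b), constants other than $K$ and $L$ depend only on $v$ and $\eta$. For the first two steps, fix a matching $M$ with vertex set $S$, and a family $\mathcal Z$ of at least $\eta n^v$ $v$-subsets of $S$, none in $M$. Note that $s:=|S|\ge\eta n$. Call a perfect matching of $S$ \emph{good} if it has at least $\theta n$ edges in $\mathcal Z$, where $\theta=\eta^2/(20v)$, and \emph{bad} otherwise.

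\medskip\noindent
\emph{Step 1. There is a $K_1$ such that $M\cup\{e_1,\dots,e_{K_1n}\}$ contains a good matching with probability $1-e^{-\Omega(n)}$.}

Let $M'$ be a uniform perfect matching of $S$. For $J\sub M$ with $|J|=j$,
$$\Pr(J\sub M')=\frac{(s/v)_j\,v!^j}{(s)_{vj}}\le(C_0n^{1-v})^j$$
for a constant $C_0$, where $(s)_j$ is the falling factorial. Suppose $j\le a:=\lfloor\eta n/(4v)\rfloor$. Given $J\sub M'$, expose $a$ further edges of $M'$ in random order. Each is uniform among the $v$-sets of unused vertices, and at most $\eta n/2$ vertices have been used. So each lies in $\mathcal Z$ with conditional probability at least $\eta/2$, and $\Pr(M'\text{ bad}\mid J\sub M')\le e^{-4cn}$ for a constant $c>0$.

Let $\mathcal W$ contain each $v$-subset of $S$ independently with probability $\pi=K_0n^{1-v}$, and let $\bar\phi$ be its expected number of perfect matchings. The expected number of bad matchings in $M\cup\mathcal W$ is
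\begin{align*}
\bar\phi\;\E\big[{\bf 1}_{\{M'\text{ bad}\}}\pi^{-|M\cap M'|}\big]
&\le\bar\phi\sum_{J\sub M}\pi^{-|J|}\Pr(J\sub M',\ M'\text{ bad})\\
&\le\bar\phi\,\big[(1+C_0/K_0)^ne^{-4cn}+2^n(C_0/K_0)^a\big].
\end{align*}
For large $K_0$ this is at most $e^{-2cn}\bar\phi$. By Markov's inequality and (\ref{plant}), with probability at least $1-2e^{-cn}$ there are at most $e^{-cn}\bar\phi$ bad matchings in $M\cup\mathcal W$, but more than $e^{-cn}\bar\phi$ in all. So one of them is good.

Now take a Poisson number of the $e_i$, with mean $K_1n/2$. Each $v$-set then appears independently, with probability at least $\pi$ if $K_1$ is large. The Poisson number exceeds $K_1n$ with probability $e^{-\Omega(n)}$, so Step 1 follows.

\medskip
Put $N=K_1n$ and $\rho=\theta/(2K_1)$. Let $\mathcal Z_i$ be the family of those $Z\in\mathcal Z$ for which $S\sm Z$ is matchable in $M\cup\{e_1,\dots,e_i\}$. These families increase with $i$.

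\medskip\noindent
\emph{Step 2. For a constant $c'>0$, $|\mathcal Z_{2N}|>\frac\rho4\binom nv$ with probability at least $1-e^{-c'n}$.}

Call $i\in(N,2N]$ a \emph{hit} if $e_i\in\mathcal Z_i$. A matching of $S\sm e_i$ cannot use $e_i$, so this is the same as $e_i\in\mathcal Z_{i-1}$. We count hits in both directions of time.

Going backward, condition on the multiset $\{e_1,\dots,e_i\}$ and on $e_{i+1},\dots,e_{2N}$. Then $e_i$ is a uniform member of the multiset. If $M\cup\{e_1,\dots,e_i\}$ contains a good matching, then at least $\theta n$ members of the multiset lie in $\mathcal Z_i$. So the event that $i$ is a hit or there is no such matching has conditional probability at least $\rho$. By Chernoff's bound and Step 1, there are at least $\rho N/2$ hits with probability $1-e^{-\Omega(n)}$.

Going forward, the event that $i$ is a hit and $|\mathcal Z_{i-1}|\le\frac\rho4\binom nv$ has conditional probability at most $\rho/4$. With probability $1-e^{-\Omega(n)}$ it occurs fewer than $\rho N/2$ times. Step 2 follows.

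\medskip\noindent
\emph{Step 3.}
Fix $I\sub[Kn]$ with $|I|\le n$. Condition on the edges $e_i$, $i\in I$, and suppose they form a matching $M$ with vertex set $S$. From the other indices form $L=\lfloor(K-1)/(2K_1)\rfloor$ batches of size $2N$, and expose the batches in turn.

Before each batch, let $\mathcal Z$ consist of the $v$-sets $Z\sub S$ for which $S\sm Z$ is not yet matchable using $M$ and the exposed batches. No edge of $M$ is in $\mathcal Z$. If $|\mathcal Z|\ge\eta n^v$, then by Step 2 the batch removes more than $\frac\rho4\binom nv$ members of $\mathcal Z$, except with conditional probability $e^{-c'n}$. Such a removal can happen at most $4/\rho$ times. Hence $S$ violates (b) with probability at most $2^Le^{-c'n(L-4/\rho)}$. There are at most $(eK)^n$ choices for $I$, and $L$ grows linearly with $K$. So a union bound proves (b) for large $K$.
\end{proof}

\section{Absorbers}\label{Abs}

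We now prove Theorem \ref{absorb}. By Lemma \ref{flex}, leftover vertices can usually be matched using random partners from a matchable set. When this fails we force them into the matching, which releases a few other vertices. To keep forced moves available, we match a vertex before it runs out of options, in the spirit of Friedman and Pippenger \cite{FP}.

\begin{lemma}\label{sparseabs}
For every $\beta>0$ there are $\Delta$, $K$ and $c_0>0$ such that the union of $3Kn$ independent uniform labeled copies of $H$ in $K_n$ is a $(\Delta,\beta)$-absorber with probability at least $1-e^{-c_0n}$.
\end{lemma}

\begin{proof}
We regard a labeled copy as an ordered $v$-tuple, and also as an edge of a hypergraph. Put
$$\tau=2v^4+2,\qquad k=2\tau+v^2+v+1,\qquad r=1+k(v-1).$$
Take $\Delta$ large in terms of $v$ and $\beta$, put $\gamma=\Delta^{-2}$ and $k'=3\Delta^2$, and then take $K$ large.

Divide the tuples into three groups of $Kn$, and let $\mathcal H$ be the hypergraph formed by the first. Generate the second group by choosing the first entries, and completing the tuples that begin with $x$ from a list of independent uniform $(v-1)$-tuples of distinct vertices of $V\sm\{x\}$. The first $k$ members of this list are the \emph{reserves} of $x$. Generate the third group in the same way, and call the first $k'$ members of the new list the \emph{trials} of $x$.

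Let $Q$ be the set of vertices having a reserve or trial that was not used. For $x\notin Q$, each reserve or trial forms an edge together with $x$. Let $N(x)$ consist of $x$ and the entries of its reserves, so $|N(x)|\le r$, and put $N(C)=\bigcup_{x\in C}N(x)$. Let $Y_0$ be the set of vertices lying in more than $\Delta/r$ of the sets $N(x)$.

For a suitable $\gamma_0=\gamma_0(v)>0$, the following hold with probability $1-e^{-\Omega(n)}$:
\begin{enumerate}
\item[(i)] $\mathcal H$ satisfies the conclusions of Lemma \ref{flex} with $\eta=\gamma$;
\item[(ii)] $|Q|\le\gamma n$ and $|Y_0|\le\gamma n$;
\item[(iii)] $|N(C)|\ge(r-2)|C|$ whenever $\gamma n\le|C|\le\gamma_0n$.
\end{enumerate}
For (ii), a vertex lies in $Q$ with probability at most $\gamma/2$ if $K$ is large. It lies in $Y_0$ with probability at most $r^j/j!\le\gamma/2$, where $j=\lfloor\Delta/r\rfloor$. Now use bounded differences. For (iii), expose the entries of the reserves of $C$ one at a time. Each lies in $C$ or repeats an earlier entry with probability at most $2r|C|/n$, and a violation needs more than $2|C|$ such entries. So the expected number of violating sets of size $j$ is at most $(en/j)^j2^{rj}(2rj/n)^{2j}\le2^{-j}$ when $\gamma_0$ is small.

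Fix everything except the values of the trials, and assume (i)--(iii).

\medskip\noindent\emph{Closed sets.}
For $Y,C\sub V$ with $|C|\le\gamma_0n$, put
$$f(Y,C)=|Y\cup N(C)|-(r-\tau)|C|.$$
Adding a vertex to $Y$ raises $f$ by at most $1$, and adding one to $C$ raises it by at most $\tau$. By (iii),
\begin{equation}\label{sizeC}
|C|\le\max\{\gamma n,\ f(Y,C)/(\tau-2)\}.
\end{equation}
Say $(Y,C)$ is \emph{closed} if $f(Y,C^+)\ge f(Y,C)$ for all $C^+\supseteq C$ with $|C^+|\le\gamma_0n$. To \emph{close} a pair is to replace $C$ by a superset that minimizes $f$. This does not raise $f$.

Suppose $(Y,C)$ is closed, $C^+\supseteq C$ and $|C^+|\le\gamma_0n$. We claim:
\begin{enumerate}
\item[($*$)] $C^+\sm C$ can be ordered so that, for each member $x$, at least $r-2\tau$ vertices of $N(x)$ lie neither in $Y\cup N(C)$ nor in $N(x')$ for an earlier $x'$.
\end{enumerate}
Indeed, for nonempty $C'\sub C^+\sm C$, closedness gives $|N(C')\sm(Y\cup N(C))|\ge(r-\tau)|C'|$. Since $\sum_{x\in C'}|N(x)|\le r|C'|$, at least $(r-2\tau)|C'|$ of these vertices lie in only one $N(x)$ with $x\in C'$. So some $x\in C'$ has $r-2\tau$ such vertices. Put it last and repeat.

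Close $(Y_0,Q)$ to obtain $(Y_0,C_0)$, and let $B=Y_0\cup C_0$. Then $f(Y_0,C_0)\le(\tau+1)\gamma n$, so (\ref{sizeC}) gives $|B|\le3\gamma n\le\beta n/\Delta$. Join two vertices of $V\sm B$ in $\Gamma$ if they lie in a common $N(x)$. Since $Y_0\sub B$, all degrees are less than $\Delta$.

Fix $D$ as in the definition of an absorber; we may assume $D\cap B=\emptyset$. Then $|D|\le3v\gamma n$, and $|D\cap N(x)|\le v$ for every $x$. There are at most $2^n$ choices for $D$. So it suffices to find, with probability at least $1-2^{-2n}$, a matching in $V\sm(B\cup D)$ that misses fewer than $v$ vertices.

\medskip\noindent\emph{The procedure.}
We maintain a closed pair $(Y,C)$, a matching $L$, and a set $S$ that is matchable in $\mathcal H$. The sets $B$, $D$, $V(L)$ and $S$ are disjoint, and
\begin{equation}\label{inv}
C\sub B\cup D\cup V(L),\qquad B\cup V(L)\sub Y\cup N(C).
\end{equation}
Let $U=V\sm(B\cup D\cup V(L)\cup S)$. Initially $(Y,C)=(Y_0,C_0)$, $L=\emptyset$, and $S$ is the vertex set of a maximal matching of $\mathcal H$ in $V\sm(B\cup D)$. Thus initially $|U|<\gamma n$.

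We are done once $|U|<v$. Until then we perform rounds, making all choices by fixed rules. Choose $x_1,\dots,x_v\in U$ and reveal their trials. The round is \emph{good} if for some $j\le k'$ the $j$th trials of the $x_i$ are disjoint subsets of $S$ whose removal leaves a set matchable in $\mathcal H$. In that case add the $v$ corresponding edges to $L$, remove their vertices from $S$, and add all $v^2$ of their vertices to $Y$. Otherwise the round is \emph{bad}, and we add $x_1,\dots,x_v$ to $C$.

In either case we then close the pair. We go through the new members $x$ of $C$ in the order given by ($*$) for the pair with which the round began, skipping any $x$ already in $B\cup D\cup V(L)$. By ($*$) and (\ref{inv}), at most $2\tau+v^2+v<k$ entries of the reserves of $x$ lie in the current $B\cup D\cup V(L)$. (The term $v^2$ accounts for the new members of $Y$, and $v$ for $D$.) So some reserve avoids this set, and we add the corresponding edge to $L$. We then take a perfect matching of $S$ in $\mathcal H$ and remove from $S$ its at most $v$ edges that meet the new edge. This adds at most $v^2$ vertices to $U$.

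At the end of the round (\ref{inv}) holds again and $x_1,\dots,x_v\in V(L)$. So no trial is examined twice, and there are at most $n$ rounds. We give up if the number of bad rounds reaches $\gamma n$.

\medskip\noindent\emph{Analysis.}
After $a$ good and $b<\gamma n$ bad rounds, $f(Y,C)\le(\tau+1)\gamma n+v^2a+\tau vb$. By (\ref{sizeC}),
$$|C|\le(2+2v)\gamma n+a/(2v^2).$$
At most $|C|$ reserves have been used, so $0\le|U|\le\gamma n-va+v^2|C|$. These two inequalities show that $a$ and $|C|$, and hence also $|V\sm S|$, are at most $\gamma n$ times a constant depending only on $v$. Since $\gamma$ is small, $|C|+v\le\gamma_0n$, and the next round can be carried out.

For a given $j$, the $v(v-1)$ entries of the $j$th trials are within total variation distance $O(1/n)$ of independent uniform vertices. Regroup them into $v-1$ groups of $v$, and apply Lemma \ref{flex}(b) to each group in turn. As $\gamma$ is small, $j$ succeeds with probability at least $1/2$. So each round is bad with conditional probability at most $2^{-k'}$, and we give up with probability at most $2^n2^{-k'\gamma n}=2^{-2n}$.
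\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
Take the constants of Lemma \ref{sparseabs}, and put $T=3Kn$ and $\eps=c_0/(6K)$. Let $\pi=K'p_0$ for a large constant $K'$. Let $F$ be the union of $T$ random labeled copies of $H$, independent of $G(n,\pi)$. For each graph $G$,
\begin{equation}\label{ratio}
\frac{\Pr(G(n,\pi)\cup F=G)}{\Pr(G(n,\pi)=G)}=\E\big[{\bf 1}_{\{F\sub G\}}\pi^{-|E(F)|}\big].
\end{equation}
Call $G$ \emph{sturdy} if it retains at least $e^{-\eps}(n)_v\pi^m$ labeled copies of $H$ whenever at most $mT$ edges are deleted. By counting sequences of $T$ edge-disjoint copies, we see that (\ref{ratio}) is at least $e^{-\eps T}$ for sturdy $G$. Being an absorber is an increasing property. So the probability that $G(n,\pi)$ is sturdy but not an absorber is at most $e^{\eps T-c_0n}=e^{-c_0n/2}$.

Sturdiness follows from a thinning argument of R\"odl and Ruci\'nski (see \cite[Chapter 2]{JLR}). Delete each edge independently with probability $\delta$, where $(1-\delta)^m=e^{-\eps/2}$. If $G(n,\pi)$ is not sturdy, then with probability at least $\delta^{mT}$ the resulting $G(n,(1-\delta)\pi)$ has at most $e^{-\eps/2}$ times its expected number of copies. By Janson's inequality and (\ref{psi}), the probability of not being sturdy is therefore at most $\delta^{-mT}e^{-cK'n}$, with $c>0$ independent of $K'$. This is at most $e^{-n}$ for large $K'$.

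So $G(n,\pi)$ is an absorber with probability $1-e^{-\Omega(n)}$. A random graph of time $s$ contains $\Omega(s/p_0)$ independent copies of $G(n,\pi)$, and the theorem follows.
\end{proof}

\section{Uncovered vertices}\label{Unc}

For general $H$ and $p$ we have no formula for $q$. The next two lemmas take the place of one.

\begin{lemma}\label{cont}
There is a $C_1=C_1(H)$ such that, for large $n$, all $t>0$ and $1/n\le\delta\le1/2$,
$$\Lambda(n',t')\ge(1-C_1\delta)\Lambda(n,t)\qquad\text{whenever }n'\ge(1-\delta)n,\ t'\ge(1-\delta)t.$$
\end{lemma}

\begin{proof}
Fix a vertex $x$. For finite $I\sub\{1,2,\dots\}$ we define $G_I$ in one of two ways. To vary the number of vertices, let $G_I$ be the part of a random graph induced on $\{x\}\cup I$. To vary the time, let $G_I$ be the union of independent random graphs of time $t/n$ indexed by $I$. In both cases, with $\rho=\max\{v,m\}$, any copy of $H$ lies in some $G_I$ with $|I|\le\rho$.

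Let $\mathcal E_j$ be the event that $x$ is uncovered in $G_{[j]}$, and let $\ell_j=-\log\Pr(\mathcal E_j)$. It suffices to prove, for $j\ge\rho$ and $h=\lfloor j/\rho\rfloor$, that
\begin{equation}\label{step}
\ell_{j+1}\le(1+\rho/h)\ell_j,
\end{equation}
since we can apply this $O(\delta n)$ times, with $j=\Theta(n)$, in each of the two settings.

For $I\sub[j]$, let $a(I)$ be the probability that $x$ is uncovered in $G_{I\cup\{j+1\}}$, given the random choices defining $G_I$. By symmetry $\alpha_i=\E[-\log a(I)\mid\mathcal E_j]$ depends only on $i=|I|$. It is nonnegative and nondecreasing in $i$. Jensen's inequality gives
$$\ell_{j+1}-\ell_j=-\log\E[a([j])\mid\mathcal E_j]\le\alpha_j .$$

Let $I_1,\dots,I_\rho$ be the complements in $[j]$ of $\rho$ disjoint $h$-sets. On $\mathcal E_j$, a copy through $x$ in $G_{[j+1]}$ needs the index $j+1$, so it lies in some $G_{I_l\cup\{j+1\}}$. By Harris' inequality, $a([j])\ge\prod_la(I_l)$ on $\mathcal E_j$. Hence $\alpha_j\le\rho\alpha_{j-h}$.

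Finally, $a([i])$ is the conditional probability of $\mathcal E_{i+1}$ given the choices defining $G_{[i]}$, and it is positive on $\mathcal E_i$. So $\E[{\bf 1}_{\mathcal E_j}\prod_{i<j}a([i])^{-1}]=1$, and Jensen's inequality gives $\ell_j\ge\sum_{i<j}\alpha_i\ge h\alpha_{j-h}$. The three estimates together give (\ref{step}).
\end{proof}

Let $G$ be a random graph of time $s$ on $N$ vertices, where
\begin{equation}\label{range}
n/2\le N\le n,\qquad t/2\le s\le t.
\end{equation}
Add a new vertex, with its edges also chosen at time $s$. Let $g=g(G)$ be the conditional probability, given $G$, that the new vertex is uncovered. Thus $\E g=q(N+1,s)$. If $b$ new vertices are added, then $\E g^b$ is the probability that none of them lies in a copy of $H$ whose other vertices are all in $G$.

\begin{lemma}\label{g}
There is a $c_1=c_1(H)>0$ such that $\Lambda\ge c_1\kappa$ and, under (\ref{range}),
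$$\Pr(g>e^{-c_1\Lambda})\le e^{-c_1\kappa n}.$$
\end{lemma}

\begin{proof}
We first show that, for some $c>0$ and all $b\ge1$,
\begin{equation}\label{gb}
\E g^b\le\exp[-c\min\{b\Lambda,\kappa n\}].
\end{equation}
Suppose $t\le1$. For each $a\in V(H)$, let $F_a$ attain the minimum in $\mu_{\{a\}}(p)$. A vertex is uncovered if for no $a$ does it play the role of $a$ in a copy of $H[F_a]$. So Harris' inequality gives $\Lambda=O(\max_a\mu_{\{a\}}(p))$. Apply Lemma \ref{janson} with the maximizing $a$. Since $1-e^{-s}\ge t/4\ge p/4$, this and (\ref{psi}) give (\ref{gb}).

If $t>1$, split the time $s$ into $\lceil t\rceil$ equal parts. In each part $\mu_{\{a\}}=\Omega(n)$ and $\Psi=\Omega(n^2)$. So $\E g^b\le\exp[-\Omega(t\min\{bn,n^2\})]$, which gives (\ref{gb}) because $\Lambda\le tn$ and $\kappa\le tn$.

In both cases, the same application of Lemma \ref{janson} with $b=1$, $N=n-1$ and $s=t$ gives $\Lambda=\Omega(\kappa)$. Finally take $b=\lfloor\kappa n/\Lambda\rfloor$, which is large by (\ref{localglobal}). Markov's inequality gives $\Pr(g>e^{-c\Lambda/2})\le e^{-cb\Lambda/2}\le e^{-c\kappa n/4}$.
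\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
Fix $\delta\le1/2$ with $C_1\delta\le c_1/4$. If $N\ge(1-\delta)n$, $s\ge(1-\delta)t$ and $b\ge2$, then Lemmas \ref{cont} and \ref{g} give
\begin{equation}\label{two}
\E g^b\le e^{-c_1(b-1)\Lambda}q^{1-c_1/4}+e^{-c_1\kappa n}\le qe^{-c_1b\Lambda/4}+e^{-c_1\kappa n}.
\end{equation}
In particular, two given vertices are both uncovered with probability $o(q/n^2)$. Bonferroni's inequality now gives the first assertion.

For the second, write $G(n,p)=W\cup G'$, with independent parts of times $\delta t$ and $(1-\delta)t$. Put $\beta=\delta/(4v)$. By Theorem \ref{absorb} and (\ref{localglobal}), $W$ is a $(\Delta,\beta)$-absorber with probability $1-o(q)$. Fix such a $W$, with its $B$ and $\Gamma$, and put $h=3v\Delta$.

For $x\in B$, let $\mathcal P_x$ consist of the subsets of $V\sm B$ that together with $x$ form the vertex set of a copy of $H$ in $G'$. Call $I\sub B$ \emph{blocked} if some set $T$ of at most $h|I|$ vertices meets every member of $\bigcup_{x\in I}\mathcal P_x$. For given $I$ and $T$ this has probability $\E g^{|I|}$, with $N=|V\sm(B\cup T)|\ge(1-\delta)n$. By (\ref{two}), the probability that some $I$ with $|I|\ge2$ is blocked is at most
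$$q\sum_{b\ge2}(n+1)^{(h+1)b}e^{-c_1b\Lambda/4}+4^ne^{-c_1\kappa n}=o(q).$$

Suppose there is no such $I$, and $X=0$. At most one singleton is blocked, since two would form a blocked pair. If there is one, choose a copy of $H$ in $G(n,p)$ containing it, with vertex set $R$; otherwise let $R=\emptyset$. For $x\in B\sm R$, discard the members of $\mathcal P_x$ that are not separated from $R$. These are the members meeting a certain set of at most $v\Delta$ vertices. No nonempty subset of $B\sm R$ is blocked, so Lemma \ref{haxell} applies to the remaining families. Thus $B$ is covered by at most $|B|$ pairwise separated copies of $H$, and $W$ completes them to a factor.
\end{proof}

\section{Blocks}\label{Blocks}

\emph{In Sections \ref{Blocks}--\ref{PL} we are in the sparse range.} Thus $q\ge n^{-O(1)}$. By Lemma \ref{g} we have $\kappa=O(\log n)$, so $p\sim t$, and also $\kappa=q^{-o(1)}$.

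Call a nonempty $F\sub V(H)$ \emph{tight} if $e(F)=d(|F|-1)$. Singletons are tight, and tight sets induce connected subgraphs. The union of two intersecting tight sets is tight, because $e(F\cup F')\ge e(F)+e(F')-e(F\cap F')$. So the maximal tight sets partition $V(H)$. We call these sets, and the subgraphs they induce, \emph{blocks}. A labeled copy of a block is a \emph{piece}, and a vertex lying in no piece is \emph{bare}. Bare vertices are uncovered.

If $A\ne V(H)$ is a block, then $e(F)-e(A)<d(|F|-|A|)$ for all $F\supsetneq A$. So $\mu_A(\pi)\ge n^{\Omega(1)}$ for $\pi\ge p_0$. By Lemma \ref{janson} and a union bound, in a random graph of time at least $t/2$ on between $n/2$ and $n+1$ vertices,
\begin{equation}\label{bare}
\text{with probability $1-n^{-\omega(1)}$, every uncovered vertex is bare.}
\end{equation}
In particular no block is a single vertex, since otherwise we would have $q=n^{-\omega(1)}$.

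\begin{proof}[Proof of Lemma \ref{reduce}]
We contract dense subgraphs, as in \cite{GM}. Let $H_0$ be the union of the blocks. It is split and has $d^*(H_0)=d$. We may assume $H_0\ne H$. Let $J$ be the multigraph formed by the edges between blocks when each block is contracted to a point. A union of $j\ge2$ blocks is not tight, so it spans fewer than $d(j-1)$ such edges. Hence $d':=d^*(J)<d$. Put $t'=t-n^{-1/d'}\log^3n$, so that $t'\ge(1-n^{-\Omega(1)})t$.

Lemma \ref{cont} gives $q(n,t')\sim q(n,t)$. A bare vertex is uncovered for $H_0$, and a vertex uncovered for $H_0$ is uncovered for $H$. So (a) follows from (\ref{bare}).

For (b), take a largest $H_0$-packing of $G$. It has $N\ge n/(2v)$ members. Regard its pieces as nodes, and regroup them at random as in Lemma \ref{spread}. The set of edges needed to turn the $N$ groups into copies of $H$ is $O(n^{-1/d'})$-spread. Split $G'$ into $\lceil\log^{3/2}n\rceil$ independent parts of equal time. By Theorem \ref{fknp}, each part contains such a set of edges with probability at least $1/2$.
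\end{proof}

We often count pieces as follows. Consider a random graph of time at most $t$ on at most $2n$ vertices. Let $R$ be a nonempty set of $O(1)$ vertices, and treat all edges inside $R$ as present. Then, for a given $y\notin R$,
\begin{equation}\label{pieces}
\begin{split}
\E\,\#\{\text{pieces meeting }R\}&=O(\kappa^m),\\
\E\,\#\{\text{pieces meeting $R$ and containing }y\}&=O(\kappa^m/n).
\end{split}
\end{equation}
Indeed, if a copy of the block $A$ meets $R$ in the image of $F\ne\emptyset$, then it needs $e(A)-e(F)\ge d(|A|-|F|)$ edges not inside $R$, and $n^{|A|-|F|}t^{e(A)-e(F)}\le\kappa^m$.

Return to the setting of (\ref{range}). Given $G$, let $g_*(G)$ be the probability that the new vertex is bare. Let $w_z$ be the expected number of pieces containing both the new vertex and $z$, and put $w(T)=\sum_{z\in T}w_z$. Then $\E w_z^j$ counts $j$-tuples of pieces through $z$, one at each of $j$ different new vertices. Applying (\ref{pieces}) $j$ times gives $\E w_z^j=O((\kappa^m/n)^j)$ for fixed $j$. By Minkowski's inequality,
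\begin{equation}\label{wmom}
\E\Big(\sum_zw_z^2\Big)^j=O\big((\kappa^{2m}/n)^j\big).
\end{equation}
Call $G$ \emph{smooth} if $\sum_zw_z^2\le\kappa^{2m+1}/n$. This holds with probability $1-O(1/\kappa)$.

\begin{lemma}\label{conc}
Let $K=n\kappa^{-4m-6}$. Under (\ref{range}) there is a number $a\sim q(N+1,s)$ such that
$$\Pr(g_*>a)\le e^{-K}\qquad\text{and}\qquad\Pr\big(G\text{ smooth},\ g_*<(1-2/\kappa)a\big)\le e^{-K}.$$
Consequently $\E g_*^b\le(1+o(1))q(N+1,s)^b$ for fixed $b$.
\end{lemma}

\begin{proof}
Let $a$ be the largest number with $\Pr(g_*\ge a)\ge e^{-K}$. Then the first inequality holds. Suppose the second fails. Apply Lemma \ref{hamming}, with the coordinate of $z$ recording the edges whose largest vertex is $z$. We obtain a smooth $G$ with $g_*(G)<(1-2/\kappa)a$, a graph $G_1$ with $g_*(G_1)\ge a$, and a set $T$ with $|T|\le\sqrt{2nK}$ and $G-T=G_1-T$. In $G$, Cauchy--Schwarz gives $w(T)\le2/\kappa$. By Harris' inequality for the edges at the new vertex,
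$$g_*(G)\ge(1-w(T))\,g_*(G-T)\ge(1-2/\kappa)\,g_*(G_1),$$
a contradiction.

The two inequalities give $(1-o(1))a\le\E g_*\le a+e^{-K}$. Since $e^{-K}=n^{-\omega(1)}$, and $\E g_*\sim q(N+1,s)\ge n^{-O(1)}$ by (\ref{bare}) and Lemma \ref{cont}, the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moments}]
By Harris' inequality, $b$ given vertices are all uncovered with probability at least $q^b$. By (\ref{bare}) this probability is at most $\E g_*^b+n^{-\omega(1)}$, with $N=n-b$ and $s=t$. Lemmas \ref{conc} and \ref{cont} bound this by $(1+o(1))q^b$.
\end{proof}

\section{Proof of Lemma \ref{excess}}\label{PE}

Now $H$ is the disjoint union of its blocks. As in proofs of hitting time results, we first cover the few vertices that lie in very few pieces, and then the rest.

Choose constants in the following order. Take $\delta\le1/(4v)$ with $3C_1\delta\le\eps/4$, and put $\beta=\delta/(4v)$. Take $\Delta$ from Theorem \ref{absorb} and put $h=3v\Delta$. Take $\zeta>0$ so small that $2\zeta(h+1)\le c_1/2$ and $nq^{2\zeta}\ge\sqrt n$. Finally take an integer $k$ with $\zeta(k/4-h-1)\ge1$.

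Write $G=G(n,p)$ as $W\cup G'\cup G''$, with independent parts of times $\delta t$, $(1-2\delta)t$ and $\delta t$. If $W$ is a $(\Delta,\beta)$-absorber, choose $B$ and $\Gamma$ as functions of $W$; otherwise let both be empty. A \emph{petal} of $x\in B$ is a subset of $V\sm B$ that together with $x$ forms the vertex set of a piece of $G'$. Call $x\in B$ \emph{rich} if it has $k$ disjoint petals, and \emph{poor} otherwise.

Let $\mathcal R$ be the event that $W$ is an absorber and that, for every nonempty set $I$ of rich vertices and every set $T$ of at most $h|I|$ vertices, some member of $I$ has a petal missing $T$.

\begin{lemma}\label{R}
$\Pr(\overline{\mathcal R})=O(q^2)$.
\end{lemma}

\begin{proof}
By Theorem \ref{absorb} we may fix an absorber $W$. For $|I|=b$ it is enough to consider $T\sub V\sm B$ with $|T|=hb$. There are at most $(en/b)^{(h+1)b}$ such pairs $(I,T)$, and at most $4^n$ pairs altogether.

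Suppose $b\ge nq^{2\zeta}$. By Lemma \ref{g}, a given $T$ meets all petals of a given $I$ with probability at most $e^{-c_1b\Lambda}+e^{-c_1\kappa n}$. Also $(en/b)^{h+1}\le e^{h+1+c_1\Lambda/2}$ and $b\ge\sqrt n$. So these pairs contribute $n^{-\omega(1)}$.

Suppose $b<nq^{2\zeta}$. Condition on $G'-B$ and define the $w_z$ from it. By (\ref{wmom}) with $j$ large, $\sum w_z^2\le q^{-\zeta}/n$ except with probability $O(q^2)$. In that case
$$w(T)^2\le hbq^{-\zeta}/n\le h(b/n)^{1/2}.$$
Disjoint petals of $x$ use disjoint sets of edges at $x$. So $x$ has $k$ disjoint petals meeting $T$ with probability at most $w(T)^k$, independently for different $x\in B$. These pairs therefore contribute at most
$$\sum_{1\le b<nq^{2\zeta}}\big[e^{h+1}h^{k/2}(b/n)^{k/4-h-1}\big]^b=O(q^2).\qedhere$$
\end{proof}

Form a multigraph $\Gamma^*$ on $V$ from $\Gamma$ by adding a loop at every vertex and, for each piece of $G$, an edge between every two of its vertices. Let $Y$ be the number of walks of length $6$ in $\Gamma^*$ whose ends are distinct poor vertices. Call a vertex \emph{spoiled} if it is within distance $3$ in $\Gamma^*$ of two distinct poor vertices, one of which may be itself. Each spoiled vertex is the middle of such a walk, so there are at most $Y$ of them.

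\begin{lemma}\label{Y}
$\E Y=O(nq^{2-\eps})$.
\end{lemma}

\begin{proof}
Condition on $W$. Consider a possible walk with distinct ends $x,y\in B$, and let $R$ be the set of vertices on the walk or in the pieces it uses. The presence of the walk depends only on edges inside $R$. Let $\mathcal Q$ be the event that some set of at most $2kv$ vertices meets all petals of $x$ and $y$ that avoid $R$. This event depends only on edges not inside $R$, and it holds if $x$ and $y$ are poor.

To bound its probability, form a set $S$ by deleting each vertex of $V\sm(B\cup R)$ independently with probability $\delta$. Given $\mathcal Q$, with probability at least $\delta^{2kv}$ the set $S$ contains no petal of $x$ or $y$. On the other hand, $|S|\ge(1-3\delta)n$ with probability $1-e^{-\Omega(n)}$. By Lemmas \ref{conc} and \ref{cont}, a given set of that size contains no such petal with probability $\E g_*^2\le2q^{2-\eps/2}$. Hence $\Pr(\mathcal Q\mid W)=O(q^{2-\eps/2})$.

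So $\E Y$ is $O(q^{2-\eps/2})$ times the expected number of all walks of length $6$. The number of these walks is at most $\sum_z\deg(z)^6$, by H\"older's inequality for the stationary random walk on $\Gamma^*$. Here $\deg(z)$ is at most $\Delta$ plus $v$ times the number of pieces at $z$. By (\ref{pieces}) the expected number of walks is $O(n\kappa^{6m})$, and $\kappa=q^{-o(1)}$.
\end{proof}

\begin{lemma}\label{det}
Let $X^*$ be the number of poor vertices that are bare in $G$. If $\mathcal R$ holds, then $\df\le X^*+Y+v-1$.
\end{lemma}

\begin{proof}
For each poor $x$ that is neither bare nor spoiled, choose a piece $K_x$ of $G$ containing $x$. These pieces are pairwise separated with respect to $\Gamma$, since otherwise two of the $x$'s would be within distance $3$ in $\Gamma^*$.

Let $y$ be a rich unspoiled vertex lying in no $K_x$. If a petal of $y$ is not separated from $K_x$, then $x$ is within distance $3$ of $y$, and there is at most one such $x$. Discard these petals. They all meet one set of at most $v\Delta$ vertices, depending on $y$. By $\mathcal R$ and the choice of $h$, Lemma \ref{haxell} applies to the remaining petals. We obtain at most $|B|$ pairwise separated pieces that cover all but at most $X^*+Y$ vertices of $B$.

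Complete these pieces to copies of $H$, one at a time. Take the missing blocks from a copy of $H$ in $W-B$ that is separated from everything chosen so far. Such a copy exists, because $W-B$ contains $n/(2v)$ disjoint copies and we need to avoid at most $v\Delta|B|<n/(2v)$ vertices. Finally, the absorber packs all but fewer than $v$ of the unused vertices outside $B$.
\end{proof}

Since $X^*\le X$, the expectation in Lemma \ref{excess} is at most $\E Y+n\Pr(\overline{\mathcal R})=O(nq^{2-\eps})$.\qed

\section{Proofs of Lemmas \ref{lower} and \ref{add}}\label{PL}

\begin{proof}[Proof of Lemma \ref{lower}]
Keep the setting of Section \ref{PE}, with $\eps=1/4$, and let $P$ be the set of poor vertices. For $x\in P$, the \emph{star} of $x$ is the set of edges of $G''$ that meet $P$ exactly in $x$. Let $\mathcal G$ record $W$, $G'$ and all of $G''$ except the stars. Let $\mathcal C_x$ be the event that some piece of $G$ meets $P$ exactly in $x$. Given $\mathcal G$, this event depends only on the star of $x$, and the stars are independent. Put $r_x=\Pr(\overline{\mathcal C}_x\mid\mathcal G)$.

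If $\mathcal C_x$ fails, then $x$ is uncovered or spoiled. So
$$\E\sum_{x\in P}r_x\le\lambda+\E Y=(1+o(1))\lambda.$$
Also every $r_x$ is at most $g(G''-P)$, defined with time $\delta t$. Since $P$ is independent of $G''$, this has expectation at most $q(\lfloor n/2\rfloor,\delta t)$, which is $o(1)$ by the first assertion of Lemma \ref{g}.

Fix $0<\xi<1/2$. By Markov's inequality and Lemmas \ref{R} and \ref{Y}, with probability at least $\xi/2$ the outcome of $\mathcal G$ satisfies $\mathcal R$ and
$$\sum_{x\in P}r_x\le(1+\xi)\lambda,\qquad\max_{x\in P} r_x\le\xi,\qquad\E[Y\mid\mathcal G]\le2^{-6v-1}nq^{3/2}.$$
For such an outcome, all the $\mathcal C_x$ hold with probability $\prod(1-r_x)\ge e^{-(1+\xi)^2\lambda}$.

Now condition on all the $\mathcal C_x$. The stars remain independent, and the probability of an event involving at most $6v$ stars grows by a factor of at most $2^{6v}$. The presence of a walk counted by $Y$ is such an event. So $Y\le nq^{3/2}$ with conditional probability at least $1/2$. Moreover $X^*=0$. Since $\df$ is a multiple of $v$, Lemma \ref{det} gives $\df\le vY$. As $\xi$ is arbitrary and $\lambda\to\infty$, we conclude that
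\begin{equation}\label{near}
\Pr(\df\le u_0)\ge e^{-(1+o(1))\lambda},\qquad\text{where }u_0=vnq^{3/2}.
\end{equation}

It remains to deal with the last $u_0$ vertices, and we may assume $u_0\ge v$. Let $U$ be a set of $u$ vertices, where $u$ is a positive multiple of $v$. Since $p^{-|E|}\le n^{\rk E}$ for $E\sub E(H)$, (\ref{second}) shows that $G[U]$ has a factor with probability at least $(u/(Cn))^u$, for a constant $C$. This event is independent of $G-U$, so
$$\Pr(\df=u)\le\binom nu\Pr(\df(G-U)=0)\le\binom nu\Big(\frac{Cn}u\Big)^u\Pr(\df=0).$$
Summing over $u\le u_0$ gives $\Pr(\df\le u_0)\le e^{O(u_0\Lambda)}\Pr(\df=0)$. Since $u_0\Lambda=o(\lambda)$, the lemma follows from (\ref{near}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{add}]
Let $G=G^+-U$, and let $\nu$ be its law conditioned on $\df(G)\le j$. We first show that this conditioning does not favor dense spots: for every edge set $E$,
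\begin{equation}\label{dom}
\nu(E\sub G)\le(2p)^{|E|}.
\end{equation}
List the packings of $K_n$ with $\lceil(n-j)/v\rceil$ members, and condition on a given one being the first contained in $G$. The remaining edges are then conditioned on a decreasing event. By Harris' inequality, $G$ is stochastically dominated by $G(n,p)\cup M$, where $M$ is a factor of $K_n$ extending the packing. Since $\nu$ is invariant under permutations of the vertices, we may replace $M$ by a uniformly random factor. This is $O(p_0)$-spread by Lemma \ref{spread}. Hence $\nu(E\sub G)\le(p+O(p_0))^{|E|}$, which gives (\ref{dom}).

Let $\Xi(G)$ be the expected number, given $G$, of pieces of $G^+$ with at least two vertices in $U$. By (\ref{pieces}), $\E\Xi=O(u^2\kappa^m/n)=o(\lambda)$. Both $\Xi$ and $\sum w_z^2$ are polynomials of bounded degree, with nonnegative coefficients, in the edge indicators of $G$. By (\ref{dom}), passing to $\nu$ multiplies their expectations by at most a constant. So with $\nu$-probability $1-o(1)$, $G$ is smooth and $\Xi(G)=o(\lambda)$.

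By Lemma \ref{lower}, the event on which we condition has probability at least $e^{-2\lambda}$. In Lemma \ref{conc} we have $K=\omega(\lambda)$, and $a\sim q$ by Lemma \ref{cont}. Hence $g_*(G)\ge(1-o(1))q$ with $\nu$-probability $1-o(1)$.

Given $G$, each possible piece with at least two vertices in $U$ is present with probability at most $p\le1/2$. So by Harris' inequality, all vertices of $U$ are bare with probability at least $g_*(G)^ue^{-2\Xi(G)}$. With $\nu$-probability $1-o(1)$ this is at least $q^ue^{-o(\lambda)}$.
\end{proof}

\section{Extensions}\label{Ext}

\begin{proof}[Proof of Theorem \ref{hyper}]
In Sections \ref{Outline}--\ref{PL}, read ``hypergraph'' for ``graph'', except that $\Gamma$ and $\Gamma^*$ remain a graph and a multigraph. The contracted object $J$ is now a multihypergraph whose edges have at least two vertices, which is all that Lemma \ref{spread} requires.

We used the fact that edges have exactly two vertices in only two places. The first is (\ref{localglobal}), which is now a hypothesis. The second is the case $t>1$ of Lemma \ref{g}. There we now have $\mu_{\{a\}}=\Omega(n^{k-1})$ and $\Psi=\Omega(n^k)$. Also $\Lambda\le tn^{k-1}$, and $\kappa\le tn^{k-1}$ because $d\ge1/(k-1)$. So (\ref{gb}) and $\Lambda=\Omega(\kappa)$ follow as before.

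When $H$ is a single edge, $p_0=n^{1-k}$ and $\Lambda=t\binom{n-1}{k-1}\le\kappa$, so the hypothesis holds.
\end{proof}

Two questions about graphs are left open. The first concerns $p=Cp_0$ with $C$ fixed. Since Theorem \ref{main} holds along every sequence with $p/p_0\to\infty$, it determines the logarithm of the probability of a factor to within a factor $1\pm\eps$ once $C\ge C(H,\eps)$. It does not give the exact constant. The second is whether Theorem \ref{pack}(c) holds for every $H$. Our proof covers all split graphs, but the reduction in Lemma \ref{reduce} loses too much for an exact statement.

\section{Appendix: proof of Theorem \ref{count}}

We show that a random graph is very unlikely to have some factors but too few. Split $G=G(n,p)$ into $L=2\lceil t\rceil$ independent parts of equal time. Each has edge probability at least $p/5$, so its expected number of factors is at least $5^{-mn/v}\E\Phi\ge e^{-mn}\E\Phi$. Let $M$ be a fixed factor. Applying (\ref{plant}) to each part gives
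$$\Pr\big(\Phi(G\cup M)\le e^{-jn}\E\Phi\big)\le e^{-(j-m)Ln}.$$
By (\ref{bias}), and since $L\ge2$,
$$\Pr\big(e^{-(j+1)n}\E\Phi<\Phi\le e^{-jn}\E\Phi\big)\le e^{(j+1)n-(j-m)Ln}\le e^{-(j-2m-1)Ln/2}.$$
Summing over $j\ge2m+5$ and using $q\ge e^{-tn}$, we get
$$\Pr\big(0<\Phi\le e^{-(2m+5)n}\E\Phi\big)\le2e^{-2Ln}\le e^{-2n}q .$$
By Theorem \ref{main}, $\Pr(\Phi>0)\ge e^{-n}$. So the probability in Theorem \ref{count} is $(1-o(q))\Pr(\Phi>0)=e^{-(1+o(1))\lambda}$.\qed

\end{document}
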